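# Combinatorial (min,+) Matrix Multiplication in $n^3/2^{\Omega(\sqrt{\log n})}$ Time, Offline and Online

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cui, Liu and Woodruff gave a deterministic combinatorial algorithm for Boolean matrix multiplication in time $n^3/2^{\Omega(\sqrt{\log n})}$. We strengthen their theorem in two ways. First, the same deterministic bound holds for the $(\min,+)$ product of arbitrary real matrices, and hence for all-pairs shortest paths. The best previous combinatorial saving was about $\log^3 n$. Second, a Las Vegas version achieves the bound *online*, when the columns of the second matrix arrive one at a time. For online $(\min,+)$ multiplication, the best previous saving we know of, by any technique, was $\log n$. We do not improve the exponent $1/2$ in the offline Boolean case. We prove that the decomposition theorem of Cui, Liu and Woodruff already has an optimal number of pieces.

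## 1. Introduction

The $(\min,+)$ product of an $n\times n$ matrix $f$ with a vector $g$ is
$$h(x)=\min_y\,\bigl(f(x,y)+g(y)\bigr).$$
A matrix product consists of $n$ such *queries* $g$. In the *online* problem, each query must be answered before the next is revealed. Boolean multiplication is the special case in which true is encoded by $0$ and false by $1$.

### Previous results

**Boolean, offline.** Abboud, Fischer, Kelley, Lovett and Meka [AFKLM] gave a combinatorial algorithm with time $n^3/2^{\Omega((\log n)^{1/7})}$. Cui, Liu and Woodruff [CLW, Theorem 1.1] improved this to $n^3/2^{\Omega(\sqrt{\log n})}$. Whether such methods extend to the $(\min,+)$ product or to the online setting was left open in [AFKLM, §1.1].

**$(\min,+)$, offline.** The fastest combinatorial algorithm, due to Chan [Cha], takes time $n^3(\log\log n)^{O(1)}/\log^3 n$. Algebraic algorithms are faster. Williams [Wil14] saved a factor $2^{\Omega(\sqrt{\log n})}$, and truly subcubic time is now known [AV, CIMY].

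**Online.** Those subcubic algorithms do not apply online, and the OMv conjecture [HKNS], which rules out polynomial savings, remains open [AV, AASW].

- For Boolean matrices, Williams [Wil07] saved $\log^2 n$ combinatorially. Larsen and Williams [LW] saved $2^{\Omega(\sqrt{\log n})}$ using randomization and fast matrix multiplication.
- Backurs and Tzamos [BT] extended the latter saving to $(\min,+)$ for matrices with at most $2^{c\sqrt{\log n}}$ distinct entries, for a small constant $c>0$.
- For general weights, the best bound we know is $O(n^2/\log n)$ per query, due to Cairo, Farina and Rizzi [CFR].

### New results

Weights are only added, subtracted and compared. Everything else runs on a RAM with $O(\log n)$-bit words.

**Theorem 1.** A deterministic combinatorial algorithm computes the $(\min,+)$ product of two $n\times n$ matrices over $\mathbb R\cup\{\infty\}$ in time $n^3/2^{\Omega(\sqrt{\log n})}$.

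**Theorem 2.** Fix $\zeta>0$. A randomized combinatorial algorithm answers online $(\min,+)$ queries to an $n\times n$ matrix over $\mathbb R\cup\{\infty\}$, and its answers are always correct. With probability $1-n^{-\omega(1)}$, for every $T$, preprocessing and the first $T$ queries take total time
$$O(n^{2+\zeta})+T\,n^2/2^{\Omega(\sqrt{\log n})}.$$
The queries may depend on the algorithm's earlier coin tosses. A deterministic algorithm achieves the same bound with $(\log n)^{1/3}$ in place of $\sqrt{\log n}$.

Theorem 1 contains the main theorem of [CLW]. By repeated squaring, it gives the same bound for real-weighted all-pairs shortest paths.

Both algorithms can also return minimizing indices. Theorem 2 therefore speeds up Viterbi decoding by a factor $2^{\Omega(\sqrt{\log n})}$, for any time-homogeneous hidden Markov model with $n$ states and $n^{\Omega(1)}$ observations.

"Combinatorial" has no formal definition. Our algorithms count common neighbours, sort, compute minimum-cost flows and scan lists. They use no bilinear identities, polynomial method or bit packing. Every sum $f(x,y)+g(y)$ is either examined or discarded by a chain of inequalities.

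For offline Boolean inputs we only match the running time of [CLW]. Their exponent $1/2$ comes from a decomposition into $2^{O(d^2)}$ pieces, and we show that this count is optimal.

**Theorem 3.** For every large even $d$, there is an input on $2^{O(d^2)}$ vertices for which any decomposition with the three properties in [CLW, Theorem 1.3] has $2^{\Omega(d^2)}$ pieces.

This is a limit of that decomposition only. It is not a lower bound for combinatorial algorithms.

### The idea

Take a minimum-cost perfect matching $\pi$ of $f$, with dual potentials $u(x)+v(y)\le f(x,y)$ that are tight on $\pi$. For a query $g$, put $\psi=g+v$. Row $x$ can improve on column $\pi(x)$ only at columns $y$ with $\psi(y)<\psi(\pi(x))$. This discards about half of the matrix, whatever the weights are.

To iterate this saving, we replace the matched edges by large pseudorandom blocks inside a minimum-cost flow. A query may have many small values of $\psi$ in a set of columns that many rows of a block avoid. We show that all such sets can be covered by a small family of *containers*, learned from the queries themselves.

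The moment and density-increment arguments of §3 adapt those of Kelley and Meka [KM] and Kelley, Lovett and Meka [KLM]. Charging the loss in size to the gain in density is due to Kelley and Lyu [KL], and is also used in [CLW]. The fractional potential and the depth jumps of §5 follow [CLW]. Learning from earlier queries appears in [LW], and comparing differences of weights goes back to Fredman [Fre]. The new ingredients are the use of flow duality to discard blocks, and the container lemma. We use no result of these papers as a black box.

## 2. Conventions

The algorithm works over any totally ordered abelian group. We encode a real $w$ as $(0,w)$ and an infinite input as $(1,0)$, ordered lexicographically. Thus all inputs may be treated as finite, and $\infty$ below denotes only the minimum of an empty set. For Boolean inputs, all weights that arise are polynomially bounded integers.

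Fix the constants
$$\delta=2^{-51},\qquad s_0=204,\qquad K=2^{s_0}=\delta^{-4},\qquad L=64K,\qquad \rho=1+2^{-14}.$$
The parameter $d$ is a sufficiently large even integer. Until §5.5 we work with one $m\times m$ matrix $f$, where $m\le 2^{2^d}$, and all implied constants are absolute. Inequalities between rationals are tested exactly by multiword arithmetic, whose cost fits within the stated bounds.

The *density* of an edge set $H$ on $P\times Q$ is $|H\cap(P\times Q)|/(|P||Q|)$. Expectations over finite sets are uniform, and different indices are sampled independently.

**Lemma 4.** Let $\xi\ge0$ be a random variable and $k\ge1$ an integer. If $\mathbb E\,\xi^d\ge 2^{(k+1)d}$, then $\Pr[\xi\ge2^s]\ge2^{-2sd}$ for some integer $s\ge k$.

*Proof.* Otherwise $\mathbb E\,\xi^d\le 2^{kd}+\sum_{s\ge k}2^{(s+1)d-2sd}\le 2^{kd}+2<2^{(k+1)d}$. ∎

## 3. Regular blocks

Fix a bipartite graph $H\subseteq X\times Y$ and a rectangle $P\times Q$. For $x\in P$, let $\Gamma(x)$ be its set of neighbours in $Q$. For nonempty $S,S'\subseteq Q$, define
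$$\kappa(S,S')=\frac{|Q|\,|S\cap S'|}{|S|\,|S'|}.$$
Call $P\times Q$ a **regular block** if every $\Gamma(x)$ is nonempty and
$$\mathbb E_{x,x'\in P}\ \kappa(\Gamma(x),\Gamma(x'))^{Ld}\le 4^d .$$
Call $W\subseteq Q$ **avoided** if at least $2^{-d}|P|$ rows of $P$ have no neighbour in $W$. Subsets of avoided sets are avoided.

**Lemma 5 (finding a block).** Let $2^{-d}<\alpha\le1$. Suppose $H$ has density at least $\delta\alpha/8$ on a given rectangle with at least $|X|/2$ rows and $|Y|/2$ columns. In time $(md)^{O(1)}$ we can find a subrectangle $P\times Q$ of one of the following types.

- **(R)** It is a regular block with $|P|=\lceil\sigma|X|\rceil$ and $|Q|=\lceil\sigma|Y|\rceil$, for some $\sigma\ge2^{-O(d)}$.
- **(D)** For some integer $s\in[s_0,d]$, it has density at least $2^{s+1}\alpha$ and area at least $2^{-O(sd)}|X||Y|$.

*Proof.* Put $\varepsilon=1/(8L)$. We maintain a rectangle of density at least $\mu$, with at least $\sigma|X|$ rows and $\sigma|Y|$ columns. Initially $\mu=\delta\alpha/8\ge2^{-2d}$ and $\sigma=1/2$. While $\mu<2K\alpha$, perform the following two steps.

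*Balance.* Put $\sigma'=2^{-3d}\sigma\le\varepsilon\mu\sigma$. Keep the $\lceil\sigma'|Y|\rceil$ columns of largest degree in the rectangle. The density is still at least $\mu$, so at least an $\varepsilon\mu$ fraction of the rows now have density at least $(1-\varepsilon)\mu$. Keep $\lceil\sigma'|X|\rceil$ of these rows. If the resulting rectangle $P\times Q$ is regular, return it.

*Increment.* Otherwise some $x_0\in P$ has $\mathbb E_x\,\kappa(\Gamma(x),\Gamma(x_0))^{Ld}>4^d$. Apply Lemma 4 to $\xi=\kappa^L$ with $k=1$. For some $j\ge1$, at least a $2^{-2jd}$ fraction of the rows satisfy $\kappa(\Gamma(x),\Gamma(x_0))\ge2^{j/L}$. Pass to these rows and to the columns $\Gamma(x_0)$. Since $2^{1/L}\ge1+5\varepsilon$, every remaining row has density at least
$$2^{j/L}(1-\varepsilon)\mu\ge(1+\varepsilon)^j\mu.$$
Also $|\Gamma(x_0)|\ge2^{-3d}|Q|$. We may therefore replace $\mu$ by $(1+\varepsilon)^j\mu$ and $\sigma$ by $2^{-6jd}\sigma$.

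Let $J$ be the sum of the values $j$ used so far. Then $\mu=(1+\varepsilon)^J\delta\alpha/8$ and $\sigma=2^{-1-6Jd}$. While the loop runs we have $J=O(1)$, so a returned block has type (R).

If the loop ends, take $s$ with $2^{s+1}\alpha\le\mu<2^{s+2}\alpha$. Then $s\ge s_0$ and $J=O(s)$, and $s\le d$ because $\mu\le1$. This gives type (D). ∎

**Lemma 6 (avoided sets are correlated).** If $S_1,\dots,S_N$ are nonempty avoided sets in a regular block, with repetitions allowed, then
$$\mathbb E_{i,j}\,\kappa(S_i,S_j)^d\ge(4K)^d.$$

*Proof.* Use the inner product $\langle\phi,b\rangle=\mathbb E_{y\in Q}\,\phi(y)b(y)$. Put
$$\phi_x=\frac{|Q|}{|\Gamma(x)|}\mathbf 1_{\Gamma(x)}-1,\qquad b_j=\frac{|Q|}{|S_j|}\mathbf 1_{S_j},\qquad M_k=\mathbb E_x\,\phi_x^{\otimes k}.$$
We have $\kappa(\Gamma(x),\Gamma(x'))=1+\langle\phi_x,\phi_{x'}\rangle$ and $\mathbb E\langle\phi_x,\phi_{x'}\rangle^k=\|M_k\|^2$. Regularity gives
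$$4^d\ge\sum_k\binom{Ld}{k}\|M_k\|^2\ge L^d\|M_d\|^2 .$$
If $x$ has no neighbour in $S_j$, then $\langle\phi_x,b_j\rangle=-1$. Since $d$ is even, Cauchy–Schwarz gives
$$2^{-d}\le\mathbb E_{x,j}\langle\phi_x,b_j\rangle^d=\bigl\langle M_d,\ \mathbb E_j\,b_j^{\otimes d}\bigr\rangle\le(4/L)^{d/2}\bigl(\mathbb E_{i,j}\,\kappa(S_i,S_j)^d\bigr)^{1/2}.$$
Square this and use $L/16=4K$. ∎

## 4. Containers

Fix a regular block $P\times Q$. A **container** is a pair $(S,s)$, where $S\subseteq Q$ and the *scale* $s$ is an integer in $[s_0,2d]$.

**Lemma 7.** There is a procedure that receives avoided sets and maintains a growing collection of *open* containers. It partitions each input $W$ into a remainder $R$ and parts, each part lying in a different open container, so that
$$|R|\le\delta|W|+2^{-2d}|Q|,\qquad \sum_{(S,s)\text{ used for }W}2^s|S|\le\frac{2|Q|}{\delta}.\tag{1}$$
It takes time $m2^{O(d^2)}$ per input and has three versions.

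- **(a) Offline, deterministic.** Given a batch of at most $2^{2^d}$ inputs, it opens at most $2^{O(sd)}$ containers of each scale $s$.
- **(b) Online, randomized.** It opens at most $2^{O(sd)}$ containers of each scale $s$, but may declare failure. The probability that it ever does so is at most $2^{-2^d}$, even if the inputs depend on its earlier coins.
- **(c) Online, deterministic.** It opens at most $2^{O(d^2)}$ containers in total.

*Proof.*

**Cutting.** Start with $R=W$, and call $R$ *active* while $|R|>\max(\delta|W|,2^{-2d}|Q|)$. For an active $R$ we will find an open container $(S,s)$ with
$$|S|>2^{-2d}|Q|\qquad\text{and}\qquad\kappa(R,S)\ge2^{s-1}.\tag{2}$$
We then *cut*: output $R\cap S$ as a part, and replace $R$ by $R\setminus S$.

The part has size at least $2^{s-1}|R||S|/|Q|\ge2^{s-1}\delta|W||S|/|Q|$. The parts are disjoint subsets of $W$, so summing proves (1). Each part also has size at least $2^{-4d}|Q|$, so an input is cut at most $2^{4d}$ times. After a cut, $R$ is disjoint from $S$, so no container is used twice for the same input.

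**The pool.** We keep a list $S_1,\dots,S_N$, initially empty. It *serves* $R$ if $N\ge1$ and $\mathbb E_j\,\kappa(R,S_j)^d\ge(2K)^d$. We append a set only if it is an active remainder that the current pool does not serve. Repetitions are allowed.

All pool members are avoided, and $\kappa(S_i,S_i)\le2^{2d}$. The rule for appending gives $\sum_{j<i}\kappa(S_i,S_j)^d\le(i-1)(2K)^d$. By Lemma 6,
$$N^2(4K)^d\le N2^{2d^2}+N^2(2K)^d.$$
Hence $N\le2^{2d^2}$ at all times. In particular, appending an active $R$ repeatedly must produce a pool that serves it. Lemma 4 then gives an $s\in[s_0,2d]$ with
$$\#\{j\le N:\ \kappa(R,S_j)\ge2^s\}\ge2^{-2sd}N.\tag{3}$$

**Version (c).** Open every pool member at every scale. Before each cut, make the pool serve $R$. Then (3) supplies a container satisfying (2).

**Version (a).** Repeat the following round while active remainders exist.

1. Append sets until the pool serves all active remainders simultaneously. This terminates because $N$ is bounded.
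2. By averaging, some $S_j$ satisfies $\mathbb E_{R\text{ active}}\,\kappa(R,S_j)^d\ge(2K)^d$. By Lemma 4, for some $s\in[s_0,2d]$, at least a $2^{-2sd}$ fraction of the active remainders have $\kappa(R,S_j)\ge2^s$.
3. Open $(S_j,s)$ and cut all those remainders.

Consider the rounds that start with the number of active remainders in $(2^{i-1},2^i]$. Together they make at most $2^{i+4d}$ cuts. So at most $2^{2sd+4d+1}$ of them have scale $s$. There are at most $2^d+1$ values of $i$, which proves the bound on open containers.

**Version (b).** Put $B_s=2^{(2s+7)d}$. After appending $S_j$, open $(S_j,s)$ with probability $\min(1,B_s/j)$, independently for each $s$. Before each cut, make the pool serve $R$ and look for an open container satisfying (2). Declare failure if there is none, or if more than $2^dB_s$ containers of some scale $s$ would be opened.

The expected number of containers of scale $s$ is at most $(1+2d^2)B_s$. By the Chernoff bound, the second kind of failure has probability at most $2d\cdot2^{-2^{7d}}$.

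For the first kind, put $\ell=2^{5d}$. For a tuple $\mathbf y\in Q^\ell$, define
$$\hat\kappa(\mathbf y,S)=\frac{|Q|}{\ell\,|S|}\,\#\{i:y_i\in S\}.$$
Fix $(\mathbf y,s,N)$, and say that index $j$ *qualifies* if $\hat\kappa(\mathbf y,S_j)\ge2^s-1$. The *bad event* for this triple is that at least $2^{-2sd}N$ indices $j\le N$ qualify, but none of them is opened at scale $s$.

Whether $j$ qualifies is determined before its coins are tossed. It is then opened with probability at least $\min(1,B_s/N)$. So the bad event has probability at most $\exp(-2^{-2sd}B_s)=\exp(-2^{7d})$. There are at most $m^\ell\le2^{2^{6d}}$ tuples and at most $2d\cdot2^{2d^2}$ pairs $(s,N)$. All bad events and the second kind of failure therefore have total probability at most $2^{-2^d}$.

Suppose no bad event occurs and the pool serves $R$. For a uniformly random $\mathbf y\in R^\ell$, the value $\hat\kappa(\mathbf y,S_j)$ is an average of $\ell$ independent variables in $[0,2^{2d}]$, with mean $\kappa(R,S_j)$. By Hoeffding's inequality, it deviates from its mean by more than $1$ with probability at most $2\exp(-2^{d+1})<1/N$.

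Hence some tuple $\mathbf y$ has error at most $1$ for all $j\le N$. By (3), at least $2^{-2sd}N$ indices qualify for this tuple, so one of them is open at scale $s$. It satisfies $\kappa(R,S_j)\ge2^s-2\ge2^{s-1}$, as required.

**Time.** In every version, each input takes part in $2^{O(d^2)}$ tests against the pool, and each test costs $m2^{O(d^2)}$. ∎

## 5. The algorithm

We use the following standard form of flow duality.

**Lemma 8.** Given $F\subseteq X\times Y$ and positive integer capacities on the vertices, we can compute $H\subseteq F$ and potentials $u,v$ in time $m^{O(1)}$ with the following properties. The degrees in $H$ respect the capacities. Every edge of $F\setminus H$ has a *saturated* endpoint, meaning one whose degree in $H$ equals its capacity. Finally,
$$f(x,y)\le u(x)+v(y)\ \text{ on }H,\qquad f(x,y)\ge u(x)+v(y)\ \text{ on }F\setminus H.\tag{4}$$

*Proof.* Direct $F$ from $X$ to $Y$, with unit capacities and costs $f$. Attach a source and a sink by zero-cost arcs that carry the vertex capacities. Compute an integral minimum-cost maximum flow by at most $m^2$ shortest-path augmentations. Let $H$ be the set of edges of $F$ that it uses. Maximality gives the claim about saturation.

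The residual graph has no negative cycle. So Bellman–Ford gives a function $\pi$ with $\pi(w')\le\pi(w)+\mathrm{cost}(w,w')$ on every residual arc. Take $u=-\pi|_X$ and $v=\pi|_Y$. ∎

### 5.1 Nodes

We build a tree whose nodes are triples $(X,Y,E)$ with $E\subseteq X\times Y$. For the current query $g$, a *call* to a node supplies a set $V\subseteq Y$. It must return
$$h_E(x)=\min\{f(x,y)+g(y):\ y\in V,\ (x,y)\in E\}\qquad(x\in X).$$
The root is the complete $m\times m$ graph, called with all columns. For any call, put
$$a=|X||Y|,\quad e=|E|,\quad q=|X||V|,\quad \alpha=e/a,\quad\beta=q/a,\quad \Phi=(aeq)^{1/3}.$$
A node stores $E$ both as a list and as a matrix. A call can therefore be answered by *scanning* in time $O(m+\min(e,q))$, where
$$\min(e,q)\le\min(\alpha,\beta)^{1/3}\,\Phi.\tag{5}$$

Each child has an integer *jump* $s\in[1,2d]$. The *depth* of a node is the sum of the jumps on its path from the root. A node is a **leaf** if its depth is at least $d$, or $\alpha\le2^{-d}$, or $\min(|X|,|Y|)\le2^{d^2}$.

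Nodes are set up when they are first called. Children with an empty side are omitted.

### 5.2 Setting up an internal node

Throughout these steps, $e$ and $\alpha$ refer to the node's original edge set $E$.

**S1.** Call a column *heavy* if its degree exceeds $\alpha|X|/\delta$. There are at most $\delta|Y|$ heavy columns. The **heavy child** consists of $X$, these columns and their edges. Let $F$ be the set of remaining edges.

**S2.** Apply Lemma 8 to $F$, with capacity $\lfloor\delta\alpha|Y|\rfloor$ on rows and $\lfloor\delta\alpha|X|\rfloor$ on columns. Then $|H|\le\delta e$. Since the node is not a leaf, each floor is at least half its argument.

**S3.** If $|H|\le\delta e/4$, call the node *degenerate*. At most half of the rows and half of the columns are saturated. Let $P_1$ and $Q_1$ be the unsaturated ones. Then $P_1\times Q_1$ has area at least $a/4$ and contains no edge of $F\setminus H$. Put $r=1$ and go to S5.

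**S4.** Otherwise, construct vertex-disjoint regular blocks $P_1\times Q_1,\dots,P_r\times Q_r$ of $H$, with size parameters $\sigma_1,\dots,\sigma_r$. To do so, apply Lemma 5 to the unused rows and columns as long as $\sum_i\sigma_i<1/32$.

The hypothesis of Lemma 5 holds. Since $|X|,|Y|>2^{d^2}$, we have $|P_i|\le2\sigma_i|X|$ and $|Q_i|\le2\sigma_i|Y|$. So at most $1/16$ of each side has been used. By the capacities, the unused vertices span at least $\delta e/4-2\delta e/16=\delta e/8$ edges of $H$.

If Lemma 5 returns a rectangle $P\times Q$ of type (D), with parameter $s$, do the following instead.

- Remove from $Q$ the columns that have fewer than $2^s\alpha|P|$ edges of $F$ into $P$.
- Make the remaining rectangle, with its $F$-edges, a **dense child** of jump $s$.
- Delete those edges from $F$, discard the blocks found so far, and return to S2.

Removing those columns loses at most half of the rectangle's $F$-edges. A dense child of jump $s$ therefore takes at least $2^{-O(sd)}a$ edges out of $F$. So there are at most $2^{O(sd)}$ such children, and the process ends. At the end, $\sum_i\sigma_i\ge1/32$ and $r\le2^{O(d)}$.

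**S5.** Put $G=F\setminus H$. Let $P_0$ and $Q_0$ be the unused rows and columns. Create:

- the **flow child** $(X,Y,H)$;
- the **leftover child** $(X,Y,G)$;
- the **cells** $(P_i,Q_j,G\cap(P_i\times Q_j))$ for $0\le i,j\le r$.

These children and the heavy child have jump $1$.

If the node is not degenerate, attach an instance of Lemma 7 to each block. Whenever an instance opens $(S,s)$, create a **container child** $(X,S,G\cap(X\times S))$ of jump $s$.

Setting up a node, including creating all its children, costs $m^{O(1)}2^{O(d^2)}$ in total.

### 5.3 Answering a call

At a leaf, or if $\beta\le2^{-d}$, we scan. Otherwise we perform the steps below and return the rowwise minimum of all their results. A degenerate node omits Q2 and Q3.

**Q1.** Call the heavy child, the dense children and the flow child, each with $V$ restricted to its columns. Let $h_H$ be the answer of the flow child.

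**Q2.** Put $t(x)=h_H(x)-u(x)$ and $\psi(y)=g(y)+v(y)$. For each $i\ge1$, let $U_i$ consist of the $\lceil2^{-d}|P_i|\rceil$ rows of $P_i$ with largest $t$, breaking ties arbitrarily. Define
$$\tau_i=\min_{x\in U_i}t(x),\qquad W_i=\{y\in V\cap Q_i:\ \psi(y)<\tau_i\}.$$
By (4), every $(x,y)\in H$ with $y\in V$ satisfies $t(x)\le\psi(y)$. Hence $H$ has no edge in $U_i\times W_i$, so $W_i$ is avoided.

Compute $h_E(x)$ directly for each $x\in\bigcup_iU_i$, in time $O(|V|)$ per row.

**Q3.** Partition each $W_i$ by Lemma 7. Call each container child that is used with its part. Call the leftover child with the union of the remainders.

**Q4.** Call each cell $(i,j)$ with $V\cap Q_j$, but **skip** the cells with $i,j\ge1$ and $\tau_i\le\tau_j$. At a degenerate node, skip only the cell $(1,1)$.

**Lemma 9.** Every call returns $h_E$.

*Proof.* Use induction from the leaves. Every finite value considered has the form $f(x,y)+g(y)$ with $(x,y)\in E$ and $y\in V$. It remains to show that every such pair is either handled or dominated.

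Step Q1 handles the pairs outside $G$, and Q4 handles the cells that are not skipped. At a degenerate node the skipped cell has no edges.

So let the node be nondegenerate, and let $(x,y)\in G$ lie in a skipped cell $(i,j)$. Step Q2 handles this pair if $x\in U_i$, and Q3 handles it if $y\in W_j$. Otherwise $t(x)\le\tau_i\le\tau_j\le\psi(y)$. By (4),
$$h_H(x)\le u(x)+v(y)+g(y)\le f(x,y)+g(y).$$
So the pair cannot improve on the answer of the flow child. ∎

### 5.4 The potential decreases

**Lemma 10.** Consider a call that performs Q1–Q4. Write $s'$ for the jump of a called child and $\Phi'$ for the potential of its call. Then $\sum\rho^{s'}\Phi'\le\Phi$.

*Proof.* For any group of children, Hölder's inequality gives
$$\sum\rho^{s'}\Phi'\le\Bigl(\sum e'\Bigr)^{1/3}\Bigl(\sum q'\Bigr)^{1/3}\Bigl(\sum\rho^{3s'}a'\Bigr)^{1/3}.\tag{6}$$
We claim the following upper bounds.

| Group | $\sum e'$ | $\sum q'$ | $\sum\rho^{3s'}a'$ |
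|---|---|---|---|
| heavy child | $e$ | $q$ | $\rho^3\delta a$ |
| flow child | $\delta e$ | $q$ | $\rho^3a$ |
| called cells | $e$ | $q$ | $\rho^3(1-2^{-11})a$ |
| leftover child | $e$ | $2\delta q$ | $\rho^3a$ |
| dense children | $e$ | $q$ | $\delta^2a$ |
| container children | $e$ | $q$ | $2\delta a$ |

The first two rows follow from S1 and S2. For the last two we will use
$$\rho^{3s}\le2^{s/2}\le\delta^22^s\qquad(s\ge s_0).\tag{7}$$

*Cells.* The cells partition $X\times Y$, which gives the first two bounds. A degenerate node skips area at least $a/4$. At any other node, for all $i,j\ge1$, at least one of $(i,j)$ and $(j,i)$ is skipped. Both have area at least $\sigma_i\sigma_ja$. The skipped area is therefore at least $\frac12(\sum_i\sigma_i)^2a\ge2^{-11}a$.

*Leftover child.* By (1), it receives at most $\delta|V|+2^{-2d}|Y|$ columns. This is at most $2\delta|V|$, because $\beta>2^{-d}$.

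*Dense children.* They are edge-disjoint, so $\sum e'\le e$. In a dense child with row set $P$ and jump $s'$, every column has degree at least $2^{s'}\alpha|P|$. Hence $\sum2^{s'}a'\le e/\alpha=a$, and (7) gives the third bound.

A column $y$ that is not heavy has at most $\alpha|X|/\delta$ edges. So the row sets of the dense children containing $y$ have total size at most $|X|/(K\delta)\le|X|$. Heavy columns lie in no dense child. Summing over $y\in V$ gives $\sum q'\le q$.

*Container children.* They receive disjoint subsets of $V$, so $\sum q'\le q$. Summing (1) over the disjoint sets $Q_i$ gives $\sum2^{s'}a'\le2a/\delta$. With (7), this gives the third bound. Every column of $G$ has degree at most $\alpha|X|/\delta$, so
$$\sum e'\le\frac\alpha\delta\sum a'\le\frac{2e}{K\delta^2}\le e.$$

Now apply (6) to the six groups and use $\delta^{1/3}=2^{-17}$:
$$\sum\rho^{s'}\Phi'\le\rho\bigl((1-2^{-11})^{1/3}+7\delta^{1/3}\bigr)\Phi\le\rho\,(1-2^{-14})\,\Phi\le\Phi.\qquad∎$$

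### 5.5 Proofs of Theorems 1 and 2

Online, we use version (b) or (c) of Lemma 7. Offline, we use version (a) and process all calls to a node as one batch. That is, we first perform Q1 and Q2 for the whole batch, then run Lemma 7(a) once per block, and then call the other children in batches. In all cases, each query calls each node at most once.

**Size of the tree.** With version (a), or with version (b) before any failure, a node has at most $2^{csd}$ children of jump $s$, for an absolute constant $c$. The jumps along any path from the root sum to less than $3d$. There are at most $2^{3d}$ such sequences of jumps, and each is followed by at most $2^{3cd^2}$ paths. So the tree has $2^{O(d^2)}$ nodes.

With version (c), each node has $2^{O(d^2)}$ children and the tree has height at most $d$. So it has $2^{O(d^3)}$ nodes.

**Scanning.** Fix a query. By Lemma 10, the sum of $\rho^{\mathrm{depth}}\Phi$ over the calls in any one generation is at most $m^2$, its value at the root. Over all calls the sum is at most $(d+1)m^2$.

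A leaf with $\min(|X|,|Y|)\le2^{d^2}$ scans at most $m2^{d^2}$ entries. Every other call scans at most $\rho^{-d}\cdot\rho^{\mathrm{depth}}\Phi$ entries:

- At depth at least $d$, the bound (5) is at most $\Phi$.
- If $\min(\alpha,\beta)\le2^{-d}$, it is at most $2^{-d/3}\Phi\le\rho^{-d}\Phi$.
- In Q2 we have $|P_i|\ge2^d$, so at most $2^{1-d}q$ entries are scanned. Since $\alpha>2^{-d}$, we have $q\le2^{d/3}\Phi$. The count is again at most $2^{-d/3}\Phi$.

**Total for an $m\times m$ matrix.** The remaining work in a call consists of sorting, splitting $V$, running Lemma 7 and merging answers. It costs $m2^{O(d^2)}$. So $T$ queries cost
$$m^{O(1)}2^{O(d^2)}+T\Bigl(O(d\rho^{-d}m^2)+m2^{O(d^2)}\Bigr),\tag{8}$$
with $d^3$ in place of $d^2$ for version (c). Version (a) requires $T\le2^{2^d}$.

**Parameters.** Pad the $n\times n$ matrix and cut it into $m\times m$ tiles, where $m=\lceil n^\gamma\rceil$ for a small constant $\gamma>0$. Treat each tile separately and take rowwise minima.

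Choose an even $d=\Theta(\sqrt{\log m})$ small enough that the factors $2^{O(d^2)}$ in (8) are at most $\sqrt m$. For large $n$ we have $n\le2^{2^d}$. Summing (8) over the $O(n^2/m^2)$ tiles gives
$$n^{2+O(\gamma)}+T\,n^2/2^{\Omega(\sqrt{\log n})}.$$
Version (a) with $T=n$ proves Theorem 1.

For Theorem 2, choose $\gamma$ small in terms of $\zeta$. Before any failure, only $n^{O(1)}$ instances of version (b) are created. Each fails with probability at most $2^{-2^d}=n^{-\omega(1)}$, whatever its inputs. If one fails, we answer the current query and all later ones by brute force, so the answers remain correct. For the deterministic bound, use version (c) with $d=\Theta((\log m)^{1/3})$. ∎

## 6. Proof of Theorem 3

Notation in this section is independent of the preceding ones. A decomposition in [CLW, Theorem 1.3] of binary matrices $A$ on $X\times Y$ and $B$ on $Y\times Z$ consists of binary pieces $A_k\le A[X_k,Y_k]$ and $B_k\le B[Y_k,Z_k]$. Write $u_k,v_k$ for their densities, $V_k=|X_k||Y_k||Z_k|$ and $V=|X||Y||Z|$. The three properties are:

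1. $AB=\sum_kA_kB_k$ over the integers.
2. Each piece has $\min(u_k,v_k)\le2^{-d}$, or has $|Y_k||Z_k|<2^d$, or is *grid-regular*.
3. $\sum_k(u_kv_k)^{1/4}V_k\le1024\,V$.

Put $\varepsilon=1/160$. In a grid-regular piece, every row of $A_k$ has density at least $(1-\varepsilon)u_k$, and
$$\bigl(\mathbb E_{x,x'\in X_k}\,c(x,x')^d\bigr)^{1/d}\le(1+\varepsilon)^2u_k^2,\qquad c(x,x')=\mathbb E_{y\in Y_k}A_k(x,y)A_k(x',y).\tag{9}$$

**The input.** Put $t=\lfloor d/10\rfloor$, $M=2^t$ and $X=Z=[M]^t$. Let $B$ be the all-ones matrix. Let $Y$ be a list of $2^{2t^2}$ independent uniformly random binary strings, with positions indexed by $[t]\times[M]$. Set $A(x,y)=1$ exactly when $y(i,x_i)=1$ for all $i$.

By Hoeffding's inequality, $A$ has density at least $2^{-t-1}$ with high probability. Also with high probability:

> (∗) For every set $I$ of $100t^2$ positions, fewer than $2^{t^2}$ strings of $Y$ have at least $0.6|I|$ ones in $I$.

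Indeed, for fixed $I$ the expected number of such strings is at most $2^{2t^2}\exp(-2t^2)\le1$. The number reaches $2^{t^2}$ with probability at most $1/(2^{t^2})!$, and there are at most $2^{tM}$ sets $I$. Fix a list $Y$ with both properties.

**A large regular piece.** Suppose there are at most $2^{t^2/2-t-2}$ pieces. The entries of $AB$ sum to at least $2^{-t-1}V$, and piece $k$ contributes at most $\min(u_k,v_k)V_k$.

If $\min(u_k,v_k)\le2^{-d}$, this contribution is at most $2^{-d/2}(u_kv_k)^{1/4}V_k$. By property 3, such pieces contribute at most $2^{10-d/2}V\le2^{-t-2}V$ in total. Hence some other piece has $V_k\ge2^{-t^2/2}V$. It has $|X_k|\ge2^{t^2/2}$ and $|Y_k|\ge2^{3t^2/2}\ge2^d$, so it is grid-regular.

**The contradiction.** Call a position *biased* if more than $2/3$ of the strings in $Y_k$ have a one there. There are fewer than $100t^2$ biased positions. Otherwise, at least $|Y_k|/6$ strings would have at least $0.6|I|$ ones in a set $I$ of $100t^2$ biased positions, contradicting (∗).

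Call a position $(i,b)$ *popular* if $X'=\{x\in X_k:x_i=b\}$ has size at least $M^{-2}|X_k|$. We claim that every popular position is biased. If not, all neighbours of $X'$ lie in at most $2/3$ of $Y_k$. Cauchy–Schwarz then gives $\mathbb E_{x,x'\in X'}\,c(x,x')\ge\frac32(1-\varepsilon)^2u_k^2$. By Jensen's inequality, the left side of (9) is at least
$$M^{-4/d}\cdot\tfrac32(1-\varepsilon)^2u_k^2>1.1\,u_k^2,$$
which contradicts (9).

At most a fraction $tM\cdot M^{-2}\le\frac12$ of the rows in $X_k$ use a position that is not popular. All other rows use only biased positions. Therefore $|X_k|\le2(100t^2)^t<2^{t^2/2}$, a contradiction. ∎

## References

- [AASW] A. Abboud, S. Akmal, R. Safier, N. Wallheimer. Lower bounds for structured OMv, APSP, and triangle detection. arXiv:2611.39095.
- [AFKLM] A. Abboud, N. Fischer, Z. Kelley, S. Lovett, R. Meka. New graph decompositions and combinatorial Boolean matrix multiplication algorithms. STOC 2024; arXiv:2311.09095.
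- [AV] J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
- [BT] A. Backurs, C. Tzamos. Improving Viterbi is hard: better runtimes imply faster clique algorithms. ICML 2017; arXiv:1607.04229.
- [CFR] M. Cairo, G. Farina, R. Rizzi. Decoding hidden Markov models faster than Viterbi via online matrix-vector (max,+)-multiplication. AAAI 2016; arXiv:1512.00077.
- [Cha] T. M. Chan. Orthogonal range searching in moderate dimensions: k-d trees and range trees strike back. Discrete Comput. Geom., 2019.
- [CIMY] T. M. Chan, R. Itakura, Z. Ma, Y. Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012.
- [CLW] P. Cui, Y. Liu, D. P. Woodruff. Combinatorial Boolean matrix multiplication in $n^3/2^{\Omega(\sqrt{\log n})}$ time. arXiv:2611.06717.
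- [Fre] M. L. Fredman. New bounds on the complexity of the shortest path problem. SIAM J. Comput., 1976.
- [HKNS] M. Henzinger, S. Krinninger, D. Nanongkai, T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
- [KL] Z. Kelley, X. Lyu. More efficient sifting for grid norms, and applications to multiparty communication complexity. arXiv:2505.01587.
- [KLM] Z. Kelley, S. Lovett, R. Meka. Explicit separations between randomized and deterministic number-on-forehead communication. STOC 2024.
- [KM] Z. Kelley, R. Meka. Strong bounds for 3-progressions. FOCS 2023.
- [LW] K. G. Larsen, R. Williams. Faster online matrix-vector multiplication. SODA 2017.
- [Wil07] R. Williams. Matrix-vector multiplication in sub-quadratic time (some preprocessing required). SODA 2007.
- [Wil14] R. Williams. Faster all-pairs shortest paths via circuit complexity. STOC 2014; arXiv:1312.6680.
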